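\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[all]{xy}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\id}{id}

\title{Smooth images of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

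\begin{document}

\begin{abstract}
We solve the problem of Remmert, Van de Ven and Lazarsfeld for all projective homogeneous manifolds: up to \'etale covers, a finite morphism onto a projective manifold is the product of an isomorphism and of morphisms onto projective spaces. In particular every smooth projective image of a rational homogeneous space is rational homogeneous. We also show that the Campana--Peternell conjecture implies that nefness of the tangent bundle descends under surjective morphisms.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon X\to Y$ be a surjective morphism from a projective homogeneous manifold onto a projective manifold of positive dimension. Two kinds of examples are evident: equivariant maps such as $G/P\to G/P'$, and finite maps onto a projective space. A problem going back to Remmert, Van de Ven and Lazarsfeld asks whether there are essentially different ones. The answer is known under various restrictions on $X$:
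\begin{itemize}
\item If $X\simeq\PP^n$, then $Y\simeq\PP^n$ \cite{Laz84}.
\item If $X=G/P$ has Picard number one, then $Y$ is a projective space or $f$ is an isomorphism. This is the theorem of Hwang and Mok \cite{HM99,HM04}, which followed work on quadrics \cite{PS89} and on Hermitian symmetric spaces \cite{Tsa93}.
\item If $X=G/P$ with $G$ \emph{simple} and $f$ is finite, the same alternative holds \cite{Lau09}.
\item If $X$ is an abelian variety, then an \'etale cover of $Y$ is the product of an abelian variety and projective spaces \cite{DHP08}; see \cite{Deb89,HM01} for earlier results.
\end{itemize}

The general case does not reduce to these, since $f$ need not respect the decomposition of $X$ into factors, as the quotient map $(\PP^1)^n\to\PP^n$ shows. This matters in applications. In their classification of normal split divisors, Floris and H\"oring \cite{FH24} meet a double cover $X\to Y$ with $X$ an arbitrary rational homogeneous space, and most of their argument deals with the cases outside the theorem of Hwang and Mok. Our first result removes all assumptions on the group and on the Picard number.

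\begin{theorem}\label{thm:rational}
Let $X$ be a rational homogeneous space, and let $f\colon X\to Y$ be a surjective morphism onto a projective manifold. Then $Y$ is rational homogeneous. More precisely, $f$ factors as
$$
X\longrightarrow X_0\times X_1\times\dots\times X_m
\xrightarrow{\ \id\times f_1\times\dots\times f_m\ }
X_0\times\PP^{k_1}\times\dots\times\PP^{k_m}\simeq Y,
$$
where the first arrow is a natural projection $G/P\to G/P'$, the $X_i$ are rational homogeneous, and the $f_i\colon X_i\to\PP^{k_i}$ are finite.
\end{theorem}

Here $X_0$ may be a point and $m$ may be zero. We obtain Theorem \ref{thm:rational} from a statement that covers all the cases listed above.

\begin{theorem}\label{thm:homogeneous}
Let $X$ be a compact homogeneous complex manifold, and let $f\colon X\to Y$ be a surjective holomorphic map onto a projective manifold. Then a finite \'etale cover of $Y$ is homogeneous. If $f$ is finite, there is a commutative diagram
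$$
\xymatrix@C=3.6em{
X'\ar[r]\ar[d]&X_0\times\prod_{i=1}^m X_i\ar[r]^{\id\times\prod f_i}&X_0\times\prod_{i=1}^m\PP^{k_i}\ar[d]\\
X\ar[rr]^f&&Y
}
$$
in which the $X_i$ are projective homogeneous manifolds, the $f_i$ are finite and surjective, and the unlabelled arrows are finite \'etale covers.
\end{theorem}

The proof needs vector fields only locally, and so it applies to a larger class of manifolds. Let $V/\Lambda$ be an abelian variety, $F$ a rational homogeneous space and $\rho\colon\Lambda\to\Aut(F)$ a homomorphism. We call the projective manifold
$$
X=(V\times F)/\Lambda,\qquad \lambda\cdot(a,x)=(a+\lambda,\rho(\lambda)x),
$$
a \emph{flat flag bundle}. By \cite{BR62}, the case of trivial $\rho$ gives exactly the projective homogeneous manifolds.

\begin{theorem}\label{thm:flat}
Let $X$ be a flat flag bundle, and let $f\colon X\to Y$ be a surjective morphism onto a projective manifold. Then $T_Y$ is nef. If $Y$ is rationally connected, then it is rational homogeneous.
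\end{theorem}

The Campana--Peternell conjecture \cite{CP91} predicts that Fano manifolds with nef tangent bundle are homogeneous.

\begin{corollary}\label{cor:nef}
Let $f\colon X\to Y$ be a surjective morphism of projective manifolds, and assume the Campana--Peternell conjecture in dimension at most $\dim X$. If $T_X$ is nef, then $T_Y$ is nef.
\end{corollary}

A proof of the conjecture has just been announced by Jiang and Li \cite{JL26}. It would make the corollary unconditional. Our three theorems do not depend on it.

Let us describe the proof when $f$ is finite and ramified. Near the ramification divisor we compare the values of a vector field on two sheets of $f$. This shows that a variety of minimal rational tangents of $Y$ is linear, so that $Y$ is covered by immersed projective spaces with trivial normal bundle. This part adapts ideas of Hwang and Mok \cite{HM04} and of Araujo \cite{Ara06}. As in \cite{Lau09}, it starts from rational curves of positive degree on a given nef divisor.

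The new work begins at this point. Several of these projective spaces may pass through a general point, so that they form an \'etale web in the sense of \cite{HN11}. We show that this web has no local monodromy, and that it comes from a smooth $\PP^k$-bundle $Y'\to S$ on an \'etale cover of $Y$. The remaining difficulty is that a fibration $G/P\to G/P'$ is usually far from being a product. We overcome it by proving that the differences of vector fields span $T_{Y'/S}$, which forces $-K_{Y'/S}$ to be nef. The argument uses neither the classification of root systems nor the theorems in the list above.

\section{Notation and basic facts}

The ground field is $\C$, varieties are irreducible, and \'etale covers are finite and connected. Our references are \cite{Kol96} for rational curves and \cite{Laz04} for positivity. We write $\PP(E)$ for the space of lines in $E$. A \emph{$\PP^k$-bundle} is a smooth projective morphism all of whose fibres are $\PP^k$. We use freely Blanchard's lemma: the action of a connected group descends along a proper surjection with connected fibres onto a normal space.

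Two examples explain the form of our statements.

\begin{example}
The symmetric square of an elliptic curve $C$ is a smooth image of $C\times C$, but it is not homogeneous. So \'etale covers are needed in Theorem \ref{thm:homogeneous}.
\end{example}

\begin{example}
If $L$ is a non-torsion line bundle of degree zero on $C$, squaring defines a ramified double cover $\PP(\sO_C\oplus L)\to\PP(\sO_C\oplus L^2)$ of flat flag bundles. No \'etale cover of the target is a product. So the decomposition in Theorem \ref{thm:homogeneous} does not extend to flat flag bundles.
\end{example}

Let $X=(V\times F)/\Lambda$ be a flat flag bundle and put $G=\Aut^\circ(F)$. The \'etale covers of $X$ are given by the subgroups of finite index of $\Lambda$. After such a cover, the Zariski closure of $\rho(\Lambda)$ is a connected commutative group $H_s\times H_u\subset G$, with $H_s$ a torus and $H_u$ unipotent. Then $\rho=\exp\circ\,\ell$ for a real linear map $\ell\colon V\to\Lie(H_s\times H_u)$. For any complex linear map $\ell'$ between the same spaces, the automorphism $(a,x)\mapsto(a,\exp(-\ell'(a))x)$ replaces $\ell$ by $\ell-\ell'$. We can therefore arrange that
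\begin{equation}\label{eq:normal}
\rho(\lambda)=u(\lambda)\exp\nu(\lambda),
\end{equation}
where $u$ takes values in the maximal compact subgroup of $H_s$ and $\nu\colon V\to\Lie H_u$ is antilinear. \emph{In Sections 2 and 3 we assume that \eqref{eq:normal} holds, with $\rho$ trivial if $X$ is homogeneous.} This condition is preserved by further \'etale covers.

The group $V\times G$ acts transitively on $V\times F$. Its Lie algebra $\g=V\oplus\Lie G$ is a $\Lambda$-module, and so defines a flat bundle $\sG$ on $X$ together with a surjection $\sG\to T_X$. The images of the local flat sections of $\sG$ will be called \emph{flat vector fields}. By \eqref{eq:normal}, the bundle $\sG$ is an iterated extension of unitary flat line bundles. In particular $T_X$ is nef.

The following fact is well known (cf.\ \cite{DPS94}).

\begin{lemma}\label{lem:nef}
Let $X\to Y$ be a surjective morphism of projective manifolds with $T_X$ nef. Then every pseudoeffective divisor on $Y$ is nef, and every big divisor is ample.
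\end{lemma}

\begin{proof}
It suffices to show that an effective divisor $D$ on $X$ is nef. Let $c\colon C\to X$ be a map from a smooth projective curve, and let $m$ be the least multiplicity of $D$ at a point of $c(C)$. The $m$-jet of an equation of $D$ is a non-zero map $c^*S^mT_X\to c^*\sO_X(D)$. Hence $\deg c^*D\geq0$.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $j\colon Z\to X$ be a morphism from a connected projective manifold. Then every holomorphic section of $j^*\sG^*$ is flat.
\end{lemma}

\begin{proof}
Decompose $\g^*$ under $H_s$. It suffices to consider a vector space $E$ on which $\lambda$ acts by $\chi(\lambda)\exp\nu(\lambda)$, with $\chi$ a unitary character, and to show that every $\pi_1(Z)$-equivariant holomorphic map $s\colon\widetilde Z\to E$ from the universal cover is constant.

Choose $e\neq0$ killed by $\nu(V)$. By induction on $\dim E$ we have $s=s_0+\phi e$, with $s_0$ constant and $\phi$ holomorphic. If $s_0\in\C e$, we may take $s_0=0$. Then $|\phi|$ descends to $Z$, and $\phi$ is constant by the maximum principle.

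Otherwise $s_0$ is a non-zero invariant vector of $E/\C e$. For $\lambda\in\pi_1(Z)$ this gives $\chi(\lambda)=1$ and $\nu(\lambda)s_0\in\C e$, and hence
$$
(\phi\circ\lambda-\phi)\,e=\nu(\lambda)s_0.
$$
Since $\nu$ is antilinear, the holomorphic form $d\phi$ on $Z$ has the same periods as an antiholomorphic form pulled back from $V/\Lambda$. By the Hodge decomposition, $d\phi=0$.
\end{proof}

Write $F=G/P$. Let $V'\subset V$ be a subspace and let $F'=G/P'$ with $P\subset P'$. The fibres of $V\times F\to V/V'\times F'$ define a regular foliation $\sF\subset T_X$, and we call such foliations \emph{invariant}. An invariant foliation is determined by its tangent space at any one point. If $\Lambda'=\Lambda\cap V'$ is a lattice in $V'$ and acts trivially on $F'$, then the leaves of $\sF$ are the fibres of the smooth morphism
$$
\pi\colon X\to\bar X=(V/V'\times F')/(\Lambda/\Lambda').
$$
We call $\pi$ a \emph{standard fibration}. Its base is again a flat flag bundle.

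\begin{lemma}\label{lem:web}
Let $\sZ\to M$ be a smooth projective morphism of smooth varieties, and let $e\colon\sZ\to X$ be an \'etale morphism. Then $T_{\sZ/M}=e^*\sF$ for an invariant foliation $\sF$, and $e$ maps each connected component of a fibre onto a leaf. On some \'etale cover of $X$, the foliation $\sF$ is given by a standard fibration.
\end{lemma}

\begin{proof}
A connected component $Z$ of a fibre is immersed in $X$ with trivial normal bundle $N_Z$. By Lemma \ref{lem:flat}, the kernel of the surjection $e^*\sG|_Z\to N_Z$ is a flat subbundle. After lifting to $\widetilde Z\to V\times F$, this says that the subspace
$$
\mathfrak k=\{v\in\g\mid v\text{ is tangent to }\widetilde Z\text{ at }z\}
$$
is independent of $z\in\widetilde Z$. So $\mathfrak k$ is a subalgebra. It contains the isotropy algebra of $z$, which is a parabolic subalgebra of $\Lie G$. Decomposing under a Cartan subalgebra, we get $\mathfrak k=V'\oplus\mathfrak p'$ with $\mathfrak p'$ parabolic. Since $\mathfrak k$ spans $T_{\widetilde Z}$, the manifold $\widetilde Z$ maps locally isomorphically to an orbit of $V'\times P'$. As $Z$ is compact, it maps onto a compact leaf of an invariant foliation.

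The leaf through the class of $(a,x)$ is the quotient of $(a+V')\times F_{x'}$ by the stabiliser of $x'$ in $\Lambda'$. Here $x'\in F'$ is the image of $x$, and $F_{x'}$ is the fibre above it. The leaf is compact if and only if this stabiliser is a lattice in $V'$. In particular only countably many invariant foliations have a compact leaf. The closed subsets of $\sZ$ on which they agree with $T_{\sZ/M}$ cover $\sZ$, so one of these subsets is $\sZ$. This defines $\sF$.

The leaves of $\sF$ in the open set $e(\sZ)$ are compact. Thus $\Lambda'$ is a lattice in $V'$, and the fixed loci of the groups $m\Lambda'$, $m\geq1$, cover a non-empty open subset of $F'$. Hence some $m\Lambda'$ acts trivially on $F'$, and it suffices to replace $\Lambda$ by $m\Lambda$.
\end{proof}

\begin{corollary}\label{cor:finite}
If a projective manifold $Y$ is the image of a flat flag bundle under a morphism, then it is the image of a flat flag bundle under a finite morphism.
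\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:web} to $f\colon X\to Y$ over a dense open set where $f$ is smooth. After an \'etale cover of $X$, the map $f$ factors as a standard fibration followed by a generically finite morphism $\bar X\to Y$. The pull-back to $\bar X$ of an ample divisor is big, so it is ample by Lemma \ref{lem:nef}.
\end{proof}

\section{Ramified covers}

This section is devoted to the following statement, from which all our results will be deduced.

\begin{theorem}\label{thm:key}
Let $X$ be a flat flag bundle, and let $f\colon X\to Y$ be a finite surjective morphism onto a projective manifold. Assume that $f$ is not \'etale. Then some \'etale cover $Y'$ of $Y$ is a $\PP^k$-bundle over a projective manifold $S$, with $k\geq1$ and $-K_{Y'/S}$ nef. If $X$ is homogeneous, then $-K_{Y'/S}$ is semiample.
\end{theorem}

We arrange \eqref{eq:normal}, and then replace $Y$ by an \'etale cover so that \emph{$f$ does not factor through any non-trivial \'etale cover of $Y$}. We will prove the theorem with $Y'=Y$.

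Put $n=\dim X$ and let $R\neq0$ be the ramification divisor. A general point $x_0$ of a component $D$ of $R$ is the centre of a polydisc $U$ on which, in suitable coordinates,
\begin{equation}\label{eq:local}
f(z_1,\dots,z_n)=(z_1^r,z_2,\dots,z_n),\qquad r\geq2.
\end{equation}
We denote by $\gamma$ the automorphism of $U$ that multiplies $z_1$ by $\zeta=\exp(2\pi i/r)$.

\subsection{Minimal rational curves}

We recall some facts about a covering family $\sK$ of rational curves of anticanonical degree $k+1$ on $Y$ whose members through a general point $y$ form a proper family. The normalised space $\sK_y$ of members marked at $y$ is smooth and projective of dimension $k-1$. These curves are immersed at $y$, and the tangent map $\tau_y\colon\sK_y\to\PP(T_{Y,y})$ is finite \cite[Thm.~3.3, 3.4]{Keb02} and birational onto its image \cite[Thm.~1]{HM04}. For a general member $c\colon\PP^1\to Y$ of a component of $\sK_y$, the projective tangent space to the image of $\tau_y$ is $\PP(T^+_c)$, where $T_c^+\subset T_{Y,y}$ is the fibre of the ample part of $c^*T_Y$ \cite[Prop.~2.6]{Ara06}.

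\begin{proposition}\label{prop:spaces}
There are an integer $k\geq1$, a smooth variety $M$ and an \'etale morphism $q\colon\PP^k\times M\to Y$ such that $q(\PP^k\times\{m\})$ meets $f(R)$ for every $m\in M$.
\end{proposition}

\begin{proof}
Fix a component $D$ of $R$ and put $B=f(D)$.

{\em Step 1. Choice of a family of curves.}
Pushing forward the ramification formula gives
$$
-(\deg f)K_Y\equiv f_*(-K_X)+f_*R.
$$
Thus $-K_Y-\varepsilon B$ is pseudoeffective for some $\varepsilon>0$. By Lemma \ref{lem:nef}, this class and $B$ are both nef. So $B$ vanishes on the part of $\overline{NE}(Y)$ where $K_Y\geq0$. Since $B\not\equiv0$, the cone theorem provides a $K_Y$-negative extremal ray $\Gamma$ with $B\cdot\Gamma>0$. Its contraction is of fibre type, because big divisors on $Y$ are ample. Hence $Y$ is covered by rational curves with class in $\Gamma$.

Among the covering families of such curves, choose $\sK$ of least anticanonical degree $k+1$. The components of a degenerate member have class in $\Gamma$ and smaller degree, so they avoid a general point. The facts recalled above therefore apply to $\sK$.

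{\em Step 2. A vector lying in all the spaces $T_c^+$.}
The evaluation map of free curves is smooth \cite[II.3.5.4]{Kol96}. So a general member $c_0$ of $\sK$ meets $B$ transversally, and we may assume that $c_0(0)=f(x_0)$ with $x_0\in D$ as in \eqref{eq:local}. Choose a flat vector field $v$ on $U$ such that $b=v(z_1)$ does not vanish at $x_0$. For $x\in U$ put
$$
w(x)=df_x(v(x))-df_{\gamma x}(v(\gamma x))\in T_{Y,f(x)}.
$$
The first coordinate of $w(x)$ is $rz_1^{r-1}(b(x)-\zeta^{-1}b(\gamma x))$. After shrinking $U$ we thus have $w(x)\neq0$ for $x\notin D$.

Let $y_1$ be the first coordinate on $f(U)$. Choose a disc $0\in\Delta\subset\PP^1$ and an analytic neighbourhood $\Omega$ of $c_0$ in $\Hom(\PP^1,Y)$ with the following properties: each $c\in\Omega$ is free, $c(\Delta)\subset f(U)$, and $y_1\circ c$ has a unique zero in $\Delta$, which is simple. For $c\in\Omega$ the curve
$$
\Delta_c=\Delta\times_{f(U)}U=\{(\xi,z_1)\mid z_1^r=y_1(c(\xi))\}
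$$
is smooth, connected and stable under $\gamma$. It is an open subset of the normalisation $C'$ of a component of $\PP^1\times_YX$.

Let $\alpha\in H^0(\PP^1,c^*\Omega_Y)$. Composing $\alpha$ with $\sG\to T_X\to f^*T_Y$ gives a section of $\sG^*$ over $C'$, which is flat by Lemma \ref{lem:flat}. So the function $\alpha(df(v))$ is constant on $\Delta_c$, and $\alpha(w(x))=0$ for all $(\xi,x)\in\Delta_c$. The common kernel of all the $\alpha$ is the ample part of $c^*T_Y$. Hence $w(x)$ belongs to its fibre at $\xi$.

{\em Step 3. Projective spaces in $Y$.}
The points $c(\xi)$ with $c\in\Omega$ and $\xi\in\Delta$ fill an open subset of $Y$. Fix a general point $y=c(\xi)$ of this set, and $x\in U$ above it. By Step 2, the non-zero vector $w(x)$ lies in $T_c^+$ for all $c$ in a non-empty analytic open subset of a component $\sK_y^1$ of $\sK_y$. Thus the general tangent space of $\tau_y(\sK_y^1)$ contains $[w(x)]$, and this variety is a cone with vertex $[w(x)]$. Its normalisation $\sK_y^1$ is smooth, so it is a linear space \cite[Lemmas 4.2, 4.3]{Ara06}.

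Hence $\sK_y^1\simeq\PP^{k-1}$. The marked section of the universal $\PP^1$-bundle over $\sK_y^1$ has normal bundle $\tau_y^*\sO(-1)$, so this bundle is the blow-up of $\PP^k$ at a point. The evaluation map contracts the section. It therefore induces a finite morphism $j\colon\PP^k\to Y$, with $y$ in its image, which sends the class of a line to the class of $\sK$ (cf.\ \cite[Lemma 3.3]{Ara06}).

{\em Step 4. Conclusion.}
The morphisms $j$ with this numerical class form a scheme of finite type, and their images cover a Zariski dense subset of $Y$. Take a general smooth $(n-k)$-dimensional subvariety $M$ of a dominating component. Then $q\colon\PP^k\times M\to Y$ is generically \'etale. Since $j^*K_Y\simeq K_{\PP^k}$, its Jacobian is a section of a line bundle that is trivial on each $\PP^k\times\{m\}$. So $q$ is \'etale after shrinking $M$. The last assertion holds because $B\cdot\Gamma>0$.
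\end{proof}

\subsection{From the web to a fibration}

\begin{proposition}\label{prop:fibration}
After replacing $X$ by an \'etale cover, there is a commutative diagram
$$
\xymatrix{
X\ar[r]^f\ar[d]_\pi&Y\ar[d]^\psi\\
\bar X\ar[r]_\sigma&S
}
$$
where $\pi$ is a standard fibration, $S$ is normal and projective, and $\sigma$ is finite and surjective. Writing $X_t=\pi^{-1}(t)$, we have $\psi^{-1}(\sigma(t))=f(X_t)$ as sets for every $t\in\bar X$. For general $t$ this fibre is $\PP^k$, and $X_t\to\PP^k$ has degree at least two.
\end{proposition}

\begin{proof}
Let $\sZ_1,\dots,\sZ_l$ be the connected components of $(\PP^k\times M)\times_YX$. The projections $e_i\colon\sZ_i\to X$ are \'etale. After shrinking $M$, the morphisms $\sZ_i\to M$ are smooth and projective. Lemma \ref{lem:web} yields invariant foliations $\sF_1,\dots,\sF_l$ of rank $k$, not necessarily distinct.

By Proposition \ref{prop:spaces} we may assume that $e_1^{-1}(R)$ maps onto $M$. It then maps onto the Stein factorisation of $\sZ_1\to M$, so it meets every connected component of every fibre. At a point of $e_1^{-1}(R)$, the kernel of $df$ is tangent to the fibre of $\sZ_1\to M$. Hence $f$ is not an immersion on the general leaf of $\sF:=\sF_1$.

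{\em Step 1. For every component $D$ of $R$, the local automorphism $\gamma$ preserves $\sF$.}
If $x\notin R$ lies in the image of every $e_i$, then
$$
\{df(\sF_{i,x})\mid 1\leq i\leq l\}=\{dq(T_{\PP^k,p})\mid q(p,m)=f(x)\}.
$$
The right-hand side depends only on $f(x)$. By the identity theorem there is therefore an index $i$ such that $\gamma_*\sF=\sF_i$ on $U$.

Suppose first that $\sF_{x_0}\subset T_{D,x_0}$. Since $\gamma$ fixes $D\cap U$ pointwise, we get $\sF_{i,x_0}=\sF_{x_0}$. Both foliations are invariant, so $\sF_i=\sF$.

Suppose now that $\sF$ is transverse to $D$ at $x_0$. Then the leaves meeting $D\cap U$ cover a neighbourhood of $x_0$. The dense open set $e_1(\sZ_1)$ is a union of leaves, so it contains a point $x_1\in D\cap U$. Near $x_1$ the foliation $\sF$ is defined by the submersion $\mathrm{pr}_M\circ q^{-1}\circ f$, where $q^{-1}$ is a suitable local inverse of $q$. This submersion is $\gamma$-invariant. So $\gamma_*\sF=\sF$ near $x_1$, and hence on $U$.

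{\em Step 2. The foliation descends to $Y$.}
Consider the rational map $x\mapsto df(\sF_x)$ from $X$ to the Grassmann bundle of $T_Y$. Let $Y_1$ be the normalisation of $Y$ in the function field of its image, so that $f$ factors as $X\to Y_1\to Y$. By Step 1, the morphism $X\to Y_1$ is $\gamma$-invariant near a general point of each component of $R$. It thus has the same ramification index as $f$ along every prime divisor. By purity of the branch locus $Y_1\to Y$ is \'etale, and so $Y_1=Y$ by our choice of $Y$.

Consequently, for general $y\in Y$ the space $df(\sF_x)$ is the same for all $x\in f^{-1}(y)$. The images of the leaves through these points are irreducible of dimension $k$, and they share a $k$-dimensional germ. So they coincide.

{\em Step 3. Construction of $\psi$.}
By Lemma \ref{lem:web} we may replace $X$ by an \'etale cover on which $\sF$ is given by a standard fibration $\pi$. The conclusion of Step 2 remains true. The cycles $f_*[X_t]$ define a morphism from $\bar X$ to the Chow variety of $Y$. Let $\sigma\colon\bar X\to S$ be the induced map onto the normalisation of its image.

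The degree of $X_t\to f(X_t)$ is constant for general $t$. So by Step 2 the map $\sigma\circ\pi$ is constant on the general fibre of $f$. The image of $X$ in $Y\times S$ is therefore finite and birational over $Y$, and it is the graph of a morphism $\psi$. The sets $f(X_t)$ with $\sigma(t)=s$ are all the support of one cycle, and their union is $\psi^{-1}(s)$. This describes the fibres of $\psi$. Since $f$ is finite, it also shows that $\sigma$ is finite.

The general fibre of $\psi$ is smooth and of the form $q(\PP^k\times\{m\})$. So it has $\PP^k$ as an \'etale cover, of degree one because $\chi(\sO_{\PP^k})=1$. Finally $X_t\to\PP^k$ is ramified for general $t$, by the choice of $\sF$.
\end{proof}

\subsection{The special fibres}

Let $\bar Y$ be the normalisation of $(Y\times_S\bar X)_{\rm red}$. This fibre product is irreducible, since it is the image of $X$. We obtain a finite surjective morphism $g\colon X\to\bar Y$ over $\bar X$.

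\begin{proposition}\label{prop:bundle}
The variety $S$ is smooth and $\psi$ is a $\PP^k$-bundle.
\end{proposition}

\begin{proof}
We may assume that $\dim S>0$.

{\em Step 1. The statement holds in codimension one.}
This step is standard, cf.\ \cite[Thm.~3.4]{Ara06}. Let $C\subset S_{\rm reg}$ be a general complete intersection curve. Then $Y_C=\psi^{-1}(C)$ is smooth, and by Tsen's theorem its generic fibre is a projective space over $\C(C)$. In particular $Y_C\to C$ has a section. Its fibres are irreducible, so they are also reduced.

The closure $H$ of a hyperplane in the generic fibre is thus relatively ample. On each fibre it has degree one and at least $k+1$ independent sections. By \cite[Thm.~1.1]{KO73} every fibre is $\PP^k$. Since $\psi$ is equidimensional, it is flat over $S_{\rm reg}$. Hence $\psi$ is a $\PP^k$-bundle over an open set $S^\circ\supset C$, whose complement has codimension at least two.

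{\em Step 2. The morphism $\bar\psi\colon\bar Y\to\bar X$ is a $\PP^k$-bundle.}
This holds over $\bar X^\circ=\sigma^{-1}(S^\circ)$. The complement of $\bar X^\circ$ and its preimages in $X$ and $\bar Y$ have codimension at least two. The assertion is \'etale local on the smooth variety $\bar X$. By purity for the Brauer group \cite[\S6]{Gro68}, we may therefore assume that $\bar Y=\PP(E)$ over $\bar X^\circ$, for a vector bundle $E$ on $\bar X^\circ$.

Let $H$ now denote the pull-back to $\bar Y$ of an ample line bundle on $Y$. Localising further, we have $H\simeq\sO_{\PP(E)}(m)$ over $\bar X^\circ$ for some $m>0$. Since $X$ is smooth, $g^*\sO_{\PP(E)}(1)$ extends to a line bundle $L$, and $L^m\simeq g^*H$ is $\pi$-ample. As $-K_{X_t}$ is nef, Kodaira vanishing shows that $\pi_*L$ is locally free.

Over $\bar X^\circ$, the trace of $g$ exhibits $E^*$ as a direct summand of $\pi_*L$. The corresponding idempotent extends to $\bar X$, so $E$ extends to a vector bundle. The algebras $\bigoplus_j\bar\psi_*H^j$ and $\bigoplus_jS^{jm}E^*$ agree on $\bar X^\circ$, and hence everywhere by normality. Thus $\bar Y=\PP(E)$.

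{\em Step 3. Descent to $S$.}
Let $S'\to S$ be the Galois closure of $\sigma$, with group $\Sigma$. The $\PP^k$-bundle $\bar Y\times_{\bar X}S'\to S'$ is the normalised pull-back of $\psi$. So $\Sigma$ acts on it, with quotient $Y\to S$.

Fix $s'\in S'$ and let $\Sigma_1$ be its stabiliser. Over a small $\Sigma_1$-invariant analytic neighbourhood $W$ of $s'$ the bundle is $W\times\PP^k$. The lifts of determinant one of the elements of $\Sigma_1$ to $W\times\C^{k+1}$ form a finite group. Averaging the trivialisation over this group and shrinking $W$, we may assume that $\Sigma_1$ acts diagonally on $W\times\PP^k$. Let $\Sigma_0$ be the kernel of its action on $\PP^k$. Then
$$
(W/\Sigma_0)\times\PP^k\longrightarrow\psi^{-1}(W/\Sigma_1)
$$
is the quotient by $\Sigma_1/\Sigma_0$. This group acts faithfully on both factors, so it acts freely in codimension one. Since $Y$ is smooth, purity of the branch locus shows that the action is free. But every element has a fixed point in the fibre $\PP^k$ over $s'$. Hence $\Sigma_1=\Sigma_0$, and $\psi$ is locally a product. As $Y$ is smooth, so is $S$.
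\end{proof}

\subsection{The relative anticanonical divisor}

The next lemma provides the vertical vector fields that we need.

\begin{lemma}\label{lem:span}
Let $h\colon Z\to\PP^k$ be a finite surjective morphism of degree at least two from a projective manifold, and let $\mathfrak b\subset H^0(Z,T_Z)$ be a subspace. Assume one of the following:
\begin{enumerate}
\item there are $v\in\mathfrak b$ and $\eta\in H^0(Z,\Omega_Z)$ with $\eta(v)\neq0$;
\item $\mathfrak b$ is the Lie algebra of a semisimple group acting transitively on $Z$.
\end{enumerate}
Then for general $y\in\PP^k$ the vectors $dh(v(z))-dh(v(z'))$, with $v\in\mathfrak b$ and $z,z'\in h^{-1}(y)$, span $T_{\PP^k,y}$.
\end{lemma}

\begin{proof}
Write $\PP^k=\PP(E)$ and $L=h^*\sO(1)$, so that $E^*\subset H^0(Z,L)$. The trace gives a splitting $h_*\sO_Z=\sO\oplus\sE^*$. By a theorem of Lazarsfeld, $\sE(-1)$ is globally generated \cite[Thm.~6.3.55]{Laz04}. For $v\in\mathfrak b$ we decompose
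$$
dh(v)=\bar v+\delta_v\in H^0(Z,h^*T_{\PP^k})=H^0(\PP^k,T_{\PP^k})\oplus\Hom(\sE,T_{\PP^k}).
$$
At a general point $y$, the image of $\delta_v$ is spanned by the differences $dh(v(z))-dh(v(z'))$. By global generation, the sum of the images of all the $\delta_v$ is the image of
$$
W\otimes\sO(1)\to T_{\PP^k}
$$
for some subspace $W\subset H^0(\PP^k,T_{\PP^k}(-1))=E$.

Suppose that the lemma fails. Then $\dim W\leq k-1$. The map above is thus the inclusion of a subbundle outside $\PP(W)$, which is empty or has codimension at least two. So $dh(v)-h^*\bar v$ lifts to a section of $W\otimes L$ on all of $Z$. The field $\bar v$ lifts to $E\otimes E^*$. Hence in the Euler sequence
\begin{equation}\label{eq:euler}
0\to\sO_Z\to E\otimes L\to h^*T_{\PP^k}\to0
\end{equation}
every $dh(v)$ has a lift
\begin{equation}\label{eq:lift}
\tilde v\in\Hom(E^*,H^0(Z,L))\quad\text{with}\quad\tilde v(W^\perp)\subset E^*.
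\end{equation}

{\em 1st case. Assume (1).}
The pull-back of \eqref{eq:euler} by $dh$ is the Atiyah extension of $L$. If $\omega\in c_1(L)$ is a K\"ahler form, the existence of $\tilde v$ thus means that the contraction $\iota_v\omega$ is $\bar\partial$-exact. Contracting the identity $\eta\wedge\omega^k=0$ with $v$ gives
$$
\eta(v)\,\omega^k=k\,\eta\wedge\iota_v\omega\wedge\omega^{k-1}.
$$
The integral of the right-hand side is zero, while $\eta(v)$ is a non-zero constant. This is a contradiction.

{\em 2nd case. Assume (2).}
The simply connected group $G_0$ with Lie algebra $\mathfrak b$ acts on $L$. Up to sign, the map $E^*\to H^0(Z,L)$, $s\mapsto v\cdot s$, is another lift of $dh(v)$. Two lifts differ by a multiple of the inclusion. Fix $0\neq s\in W^\perp$. By \eqref{eq:lift} we have
$$
\C s+\mathfrak b\cdot s\subset E^*,
$$
so the orbit of $[s]$ in $\PP(H^0(Z,L))$ has dimension at most $k$.

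By the Borel--Weil theorem $H^0(Z,L)$ is irreducible. Since $L$ is ample, the unique closed orbit in its projectivisation has dimension $\dim Z=k$. Therefore $[s]$ lies in the closed orbit, and $\C s+\mathfrak b\cdot s=E^*$. It follows that a Borel subgroup of $G_0$ fixes $[s]$ and preserves $E^*$, so $h$ is equivariant under this subgroup.

Its unipotent radical acts on the affine variety $\{s\neq0\}=h^{-1}(\mathbb A^k)$ with a dense orbit, by the Bruhat decomposition. Orbits of unipotent groups on affine varieties are closed, so this action is transitive. Thus $h$ is \'etale over $\mathbb A^k$. It then has degree one, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
It remains to prove the assertions on $-K_{Y/S}$. Let $V'$, $\Lambda'$ and $F'$ be the data defining $\pi$, and let $\mathfrak a\subset\g$ be the subspace fixed by $\Lambda'$. It is a $\Lambda/\Lambda'$-module, and so defines a flat bundle $\sA$ on $\bar X$ with $\pi^*\sA\subset\sG$. The bundle $\sA$ is an iterated extension of numerically trivial line bundles, and it is trivial if $X$ is homogeneous.

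The elements of $\sA_t$ are sections of $T_X|_{X_t}$. Those tangent to $X_t$ include a space $\mathfrak b$ as in Lemma \ref{lem:span}. Indeed, if $V'\neq0$, then $V'\subset\mathfrak a$ satisfies (1), with $\eta$ pulled back from $V/\Lambda$. If $V'=0$, then $\mathfrak a=\g$ and $X_t$ is a fibre $P'/P$ of $F\to F'$. In this case the semisimple part of a Levi subgroup of $P'$ gives (2).

Let $d=\deg g$, let $\hat X\to\bar Y$ be the Galois closure of $g$, and let $p_1,\dots,p_d\colon\hat X\to X$ be the morphisms over $\bar Y$. The maps $\mu=f\circ p_i$ and $\hat\pi=\pi\circ p_i$ do not depend on $i$. Consider
$$
\theta_i\colon\hat\pi^*\sA\longrightarrow p_i^*T_X\xrightarrow{\ df\ }\mu^*T_Y.
$$
The composition $\pi^*\sA\to T_X\to\pi^*T_{\bar X}$ is pulled back from $\bar X$. Hence $d\psi\circ\theta_i$ is independent of $i$, and the differences $\theta_i-\theta_1$ define a morphism
$$
\hat\pi^*\sA^{\oplus(d-1)}\longrightarrow\mu^*T_{Y/S}.
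$$
It is generically surjective, by Lemma \ref{lem:span} applied to $X_t\to\PP^k$ for general $t$.

Its $k$-th exterior power is a non-zero map from an iterated extension of numerically trivial line bundles to $\mu^*\sO_Y(-K_{Y/S})$. So $\mu^*(-K_{Y/S})$ is numerically equivalent to an effective divisor. Thus $-K_{Y/S}$ is pseudoeffective, and it is nef by Lemma \ref{lem:nef}.

If $X$ is homogeneous, then $\mu^*\sO_Y(-K_{Y/S})$ has a non-zero section. Taking its norm, we see that a multiple of $-K_{Y/S}$ is effective. Effective divisors on $X=V/\Lambda\times F$ are semiample, so $f^*(-K_{Y/S})$ is semiample. Taking norms of sections that vanish nowhere on a given fibre of $f$, we conclude that $-K_{Y/S}$ is semiample.
\end{proof}

\section{Proof of the main theorems}

\begin{lemma}\label{lem:trivial}
Let $\psi\colon Y\to S$ be a $\PP^k$-bundle over a projective manifold, with $-K_{Y/S}$ semiample. Then $\psi$ becomes trivial on an \'etale cover of $S$.
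\end{lemma}

\begin{proof}
Let $\varphi\colon Y\to Y''$ be the morphism with connected fibres defined by $-K_{Y/S}$. It is finite on every fibre $Y_s$. For any smooth projective curve $C\to S$ we have $Y_C=\PP(E)$ and $(-K_{Y_C/C})^{k+1}=0$. So $\varphi(Y_C)$ has dimension $k$, and it equals $\varphi(Y_s)$ for every $s$ in the image of $C$. Hence $\varphi(Y_s)=Y''$ for all $s\in S$.

A general fibre $Z$ of $\varphi$ is therefore finite and surjective over $S$. The determinant of $T_{Y/S}|_Z\to N_{Z/Y}$ is a non-zero map between numerically trivial line bundles. It vanishes nowhere, so $Z\to S$ is \'etale.

Take the fibres of $\varphi$ through $k+2$ general points of a general $Y_s$. After an \'etale cover of $S$, they give $k+2$ sections which form a projective frame of $Y_s$, and on which $K_{Y/S}$ is numerically trivial. Over a curve $C$ through $s$ they correspond to line subbundles $L_i\subset E$ with $(k+1)\deg L_i=\deg E$. The direct sum of any $k+1$ of them injects into $E$ and has the same degree, so it equals $E$. Thus the sections form a projective frame in every fibre, and they trivialise $\psi$.
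\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homogeneous}]
The Stein factorisation of $f$ is projective, and it is homogeneous by Blanchard's lemma. So we may assume that $f$ is finite. We argue by induction on $\dim X$. If $f$ is \'etale, we take $X_0=X$ and $m=0$.

Otherwise Theorem \ref{thm:key} and Lemma \ref{lem:trivial} give an \'etale cover $\PP^k\times S\to Y$ with $k\geq1$. A connected component $X'$ of $X\times_Y(\PP^k\times S)$ is an \'etale cover of $X$, so it is homogeneous. Let
$$
X'\to X_1\to\PP^k,\qquad X'\to X_S\to S
$$
be the Stein factorisations. By Blanchard's lemma $X_1$ and $X_S$ are homogeneous, and $X'\to X_1\times X_S$ is equivariant under $\Aut^\circ(X')$. This map is finite, and it is surjective for dimension reasons. By generic smoothness and equivariance it is \'etale. We now apply the induction hypothesis to $X_S\to S$, and pull back the resulting \'etale cover of $X_S$ to $X'$.
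\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
By Blanchard's lemma, the first map in the Stein factorisation of $f$ is a natural projection $G/P\to G/P'$. Apply Theorem \ref{thm:homogeneous} to the finite morphism $G/P'\to Y$. The manifold $G/P'$ and its smooth images are rationally connected, hence simply connected. So all the \'etale covers in the diagram are isomorphisms, and the $X_i$ are rational homogeneous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
We use induction on $\dim Y$. By Corollary \ref{cor:finite} we may assume that $f$ is finite. If $f$ is \'etale, then $T_Y$ is nef. If moreover $Y$ is rationally connected, then $X\simeq Y$ is simply connected, so $X=F$.

Otherwise let $\psi\colon Y'\to S$ be given by Theorem \ref{thm:key}. The manifold $S$ is the image of an \'etale cover of $X$, so $T_S$ is nef by induction. Let $c\colon C\to Y'$ be a map from a smooth projective curve, and write $Y'\times_SC=\PP(E)$. Since $-K_{\PP(E)/C}$ is nef, $E$ is semistable \cite[Prop.~6.4.11]{Laz04}. Hence $E^*\otimes E$ is nef, and so is its quotient $c^*T_{Y'/S}$. Thus $T_{Y'}$ is an extension of nef bundles, and $T_Y$ is nef.

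If $Y$ is rationally connected, then $Y'=Y$, and $S$ is rational homogeneous by induction. As $-K_{Y/S}$ is nef and $\psi$-ample, the divisor $-K_Y=-K_{Y/S}-\psi^*K_S$ is ample. By the basepoint-free theorem $-K_{Y/S}$ is semiample, and Lemma \ref{lem:trivial} gives $Y\simeq\PP^k\times S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nef}]
By \cite[Main Theorem]{DPS94}, the Albanese map of some \'etale cover of $X$ is a smooth fibration whose fibres are Fano manifolds with nef tangent bundle. Since the anticanonical bundle is nef, this fibration is locally constant, that is, associated with a representation of the fundamental group of the base \cite{Cao19,CCM21}. By assumption its fibres are homogeneous. So the cover is a flat flag bundle, and Theorem \ref{thm:flat} applies.
\end{proof}

We finish with the relation to normal split divisors. By \cite[Thm.~1.1]{FH24}, a smooth prime divisor with split normal sequence in a rational homogeneous space is pulled back under a fibration onto a projective space or a quadric. Together with Theorem \ref{thm:rational}, this gives an analogue of the Chevalley--Shephard--Todd theorem.

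\begin{corollary}
Let $X$ be a rational homogeneous space and $\Sigma\subset\Aut(X)$ a finite group such that $X/\Sigma$ is smooth. Then $X=X_0\times X_1\times\dots\times X_m$ and $\Sigma=\Sigma_1\times\dots\times\Sigma_m$ with $\Sigma_i\subset\Aut(X_i)$. For $i\geq1$ the quotient $X_i/\Sigma_i$ is a projective space, and $X_i$ is a projective space, a quadric or a power of $\PP^1$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:rational} to the quotient map. The group $\Sigma$ acts on the Stein factorisations $X_i$, so it embeds in $\prod_i\Aut(X_i/\PP^{k_i})$. Comparing orders shows that this is an equality and that each $f_i$ is Galois. We may thus assume that $X/\Sigma\simeq\PP^k$, with $k\geq3$ and $\Sigma\neq1$.

As $\PP^k$ is simply connected, $\Sigma$ is generated by elements that fix a prime divisor pointwise. Such a divisor is smooth, and the decomposition into eigenbundles splits its normal sequence. If $X$ has Picard number one, we conclude by \cite{FH24}.

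Otherwise $\Sigma$ permutes the rays of the simplicial nef cone of $X$ transitively, because $N^1(X)^\Sigma$ has dimension one. So one of our generators acts non-trivially on $N_1(X)$. Its fixed divisor is pulled back from a projective space or a quadric $Q$. This generator therefore fixes all the extremal rays contracted by $X\to Q$. There must be at least two other rays, so $Q\simeq\PP^1\times\PP^1$. Thus one ray of the nef cone, and hence every ray, defines a fibration onto $\PP^1$. It follows that $X\simeq(\PP^1)^k$.
\end{proof}

\begin{remark}
Conversely, Theorem \ref{thm:rational} gives a short proof of the ample case of \cite{FH24}. Let $N\subset X$ be a smooth ample normal split divisor with $\dim X\geq3$, other than a hyperplane in a projective space. By the argument of Beauville and M\'erindol (\cite{BM87}, \cite[Prop.~3.2]{FH24}), it is the fixed locus of an involution, whose quotient is then smooth. Since the ramification divisor $N$ is ample, the decomposition of Theorem \ref{thm:rational} has only one factor. So $X$ is a double cover of a projective space. The branch divisor is isomorphic to $N$, and is thus a homogeneous hypersurface of even degree. Hence it is a quadric, and so is $X$.
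\end{remark}

\end{document}
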